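\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}[section]
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\wh}{\widehat}
\newcommand{\Sum}{\mathscr{S}}
\newcommand{\Ba}{\mathfrak{B}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1.} }{\hfill$\Box$\par\medskip}

\title{Borel summation of the large-$N$ expansion\\ of the Hermitian matrix model}
\author{Claude}
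\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the large-$N$ expansion of the Hermitian matrix model with polynomial potential is Borel summable, for every off-critical spectral curve and any number of cuts. The Borel transform extends to the plane slit along finitely many rays, which start at the instanton actions. The singularities attached to the cuts are exactly those of the Gaussian model. When no other instanton action is imaginary, the Borel sum equals a convergent matrix integral at every finite $N$.
\end{abstract}

\section{Introduction}

This article addresses a question which all-order asymptotic theorems for matrix integrals leave open: can the divergent large-$N$ series be summed, and does its sum give back the integral?

The basic example is the Coulomb gas formed by the eigenvalues of a random Hermitian matrix in a potential $V$. Its free energy has an expansion in powers of $N^{-2}$ \cite{tH,BIPZ}, whose coefficients are computed by the topological recursion \cite{Ey04,CE,EO}. That the series is asymptotic to the integral was proved for one cut in \cite{APS,EM,BG1} and for several cuts in \cite{BG2}. Borot, Guionnet and Kozlowski \cite{BGK} established such expansions for general mean-field interactions. These theorems determine the partition function only up to a factor $1+O(N^{-\infty})$, and the coefficient of order $g$ typically grows like $(2g)!$.

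We sum the series for the Hermitian model with polynomial potential, at any coupling and for any number of cuts. The summability theorem holds for the topological recursion on every curve $y^2=Q(x)$ with $Q$ an off-critical polynomial.

\subsection{The model}

\subsubsection{The partition function}

Let $V$ be a complex polynomial of degree at least $2$. Let $\Gamma_1,\dots,\Gamma_s$ be contours whose ends go to infinity in directions where $\re(V/\hbar)\to+\infty$. For $\mathbf N=(N_1,\dots,N_s)$, put
\begin{equation}\label{ZN}
\mathcal Z_{\mathbf N}(\hbar)=\frac1{\prod_jN_j!}\int_{\Gamma_1^{N_1}\times\cdots\times\Gamma_s^{N_s}}\prod_{i<k}(x_i-x_k)^2\prod_i e^{-V(x_i)/\hbar}\,\dd x_i .
\end{equation}
The numbers $t_j=\hbar N_j$ are the filling fractions. For $V=x^2/2$ and the single contour $\R$, the integral is $\mathcal Z^\G_N(\hbar)=(2\pi)^{N/2}\hbar^{N^2/2}\prod_{k<N}k!$. The large-$N$ expansion is the series
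\begin{equation}\label{expansion}
\ln\frac{\mathcal Z_{\mathbf N}}{\prod_j\mathcal Z^\G_{N_j}}\;\sim\;\sum_{g\ge0}\hbar^{2g-2}P_g ,\qquad \hbar\to0\text{ with }t_j\text{ fixed}.
\end{equation}
For real $V$, with disjoint intervals in place of the $\Gamma_j$, this is the fixed filling fraction model of \cite{BGK} with $\beta=2$ and a one-body potential.

\subsubsection{The spectral curve}

The coefficients are invariants of a curve $y^2=Q(x)$.

\begin{hypothesis}[Off-criticality]\label{hyp}
$Q=M^2\sigma$ for polynomials $M$ and $\sigma$, where $\sigma$ is monic and non-constant, its zeros are simple, and $M$ does not vanish on the set $\mathsf R$ of these zeros.
\end{hypothesis}

Let $\Sigma$ be the compact Riemann surface of $\sqrt\sigma$, with involution $\iota$, and let $\eta=y\,\dd x$. Choose a symplectic basis of cycles. Let $B$ be the symmetric bidifferential with principal part $\dd z\,\dd w/(z-w)^2$ on the diagonal and vanishing $A$-periods. Starting from $\omega_{0,2}=B$, the topological recursion \cite{EO} defines
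\[
\omega_{g,n+1}(p_0,I)=\sum_{a\in\mathsf R}\Res_{p=a}\frac{\int_{\iota p}^pB(p_0,\cdot)}{4\eta(p)}\Big[\omega_{g-1,n+2}(p,\iota p,I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1,|I_1|+1}(p,I_1)\,\omega_{g_2,|I_2|+1}(\iota p,I_2)\Big],
\]
where terms containing $\omega_{0,1}$ are omitted. We study the formal series
\[
F=\sum_{g\ge2}\hbar^{2g-2}F_g,\qquad Z=e^F,\qquad F_g=\frac1{2-2g}\sum_{a\in\mathsf R}\Res_{p=a}\ \omega_{g,1}(p)\int_a^p\eta .
\]
For the Gaussian curve $y^2=x^2/4-t$ we write $F^\G(t)$ and $Z^\G(t)$. In terms of the Bernoulli numbers, $F_g^\G(t)=\frac{\mathrm b_{2g}}{2g(2g-2)}t^{2-2g}$; see for instance \cite{IKT}.

A \emph{matrix model curve} is one in which the points of $\mathsf R$ are joined in pairs by disjoint arcs $\gamma_1,\dots,\gamma_s$, called the cuts, and $B$ has zero periods around the cuts. We fix a branch of $y$ off the cuts. The potential and the filling fractions are then determined by
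\[
\tfrac12V'(x)-y(x)=O(1/x),\qquad t_j=-\frac1{2\ii\pi}\oint_{\gamma_j}y\,\dd x .
\]
For $g\ge2$, the coefficients in \eqref{expansion} are $P_g=F_g-\sum_jF^\G_g(t_j)$ \cite{Ey04,CE}.

\subsubsection{Instanton actions}

Put $\varphi=2\int y\,\dd x$. A \emph{trajectory of direction $\theta$} is a curve in the $x$-plane along which $\dd\varphi\in e^{\ii\theta}\R$. A \emph{saddle connection} $\gamma$ is a trajectory joining two zeros of $Q$ and containing no other zero. Its \emph{action} $\mathcal A_\gamma=2\int_\gamma y\,\dd x$ is defined up to sign. We call $\gamma$ \emph{relevant} if it has at least one end in $\mathsf R$.

There are finitely many saddle connections. A cut of an off-critical equilibrium measure is one, with action $\pm2\ii\pi t_j$. A saddle connection from an edge to a zero of $M$ describes the tunnelling of one eigenvalue. We put
\[
\mathsf D=\C\setminus\bigcup_{\gamma\text{ relevant}}\pm[1,\infty)\,\mathcal A_\gamma,\qquad
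\delta(\theta)=\min\Big(1,\min_{\gamma\text{ relevant}}|\im(e^{-\ii\theta}\mathcal A_\gamma)|\Big).
\]

\subsection{Motivation}

Physicists have made three predictions about \eqref{expansion}.
\begin{itemize}
\item The series is Borel summable in generic directions, and its Borel singularities lie at instanton actions. This goes back to Shenker \cite{Sh} and David \cite{Da}. It was developed and tested numerically by Mari\~no, Schiappa and Weiss \cite{MSW}.
\item The singularities attached to an $A$-cycle are universal, and equal to those of the Gaussian model computed in \cite{PS}. This is the boundary condition from which Gu and Mari\~no \cite{GM} derive their multi-instanton formulae. It is a case of the conjecture of Iwaki and Mari\~no \cite{IM} relating Stokes constants to counts of saddle connections.
\item Borel sums, added over filling fractions, reproduce the integral at finite $N$ \cite{Ma,Ey09}. Numerical evidence for the quartic model is given in \cite{CSV}.
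\end{itemize}
For general curves, the closest rigorous result we know is the factorial upper bound on $F_g$ of Borot, Eynard and Giacchetto \cite{BEG}. It shows that the Borel transform converges in some disc. To our knowledge, summability has been proved only for special curves of genus $0$. These include the hypergeometric curves, whose $F_g$ are explicit \cite{IK}, the correlators of the Airy curve \cite{EGGGL}, and double scaling limits governed by a differential equation in $\hbar$, to which \cite{Co} applies.

\subsection{Main results}

The Borel transform of $f=\sum_{m\ge0}f_m\hbar^m$ is $\wh f(\xi)=\sum_{m\ge1}f_m\xi^{m-1}/(m-1)!$. We call $f$ \emph{Borel summable in the direction $\theta$} if $\wh f$ converges near $0$ and extends, with at most exponential growth, to a sector around $e^{\ii\theta}\R_+$. Its sum is
\[
\Sum_\theta f(\hbar)=f_0+\int_0^{e^{\ii\theta}\infty}e^{-\xi/\hbar}\,\wh f(\xi)\,\dd\xi .
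\]

\begin{theorem}\label{T1}
Assume Hypothesis~\ref{hyp}. Then $\wh F$ and $\wh Z$ extend holomorphically to $\mathsf D$, and there are constants $C$ and $\kappa<1$ such that
\begin{equation}\label{growth}
|\wh Z(re^{\ii\theta})|\le\exp\big(C\,\delta(\theta)^{-C}(1+r)^\kappa\big).
\end{equation}
The series $F$ and $Z$ are Borel summable in every direction with $\delta(\theta)>0$, hence in all directions but finitely many.
\end{theorem}

In particular $\limsup_g(|F_g|/(2g)!)^{1/2g}\le1/\min|\mathcal A_\gamma|$, the minimum being over relevant $\gamma$. Since $\kappa<1$, the sum $\Sum_\theta Z$ converges on the whole half-plane $\re(e^{\ii\theta}/\hbar)>0$.

\begin{theorem}\label{T2}
Assume Hypothesis~\ref{hyp}. Let $\gamma_1,\dots,\gamma_s$ be pairwise disjoint saddle connections with both ends in $\mathsf R$ and actions $2\ii\pi t_j$. Assume that $B$ has zero period on the closed lift of each $\gamma_j$. Then
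\[
Y=Z\Big/\prod_{j=1}^sZ^\G(t_j)
\]
is Borel summable in every direction $\theta$ which is not the direction of another relevant saddle connection. In a sector around such a direction, $|\wh Y(\xi)|\le\exp(C(1+|\xi|)^\kappa)$.
\end{theorem}

The Gaussian series has the explicit Borel transform
\begin{equation}\label{gauss}
\wh{F^\G(t)}(\xi)=\frac1\xi\Big[\frac{t^2}{\xi^2}-\frac1{12}-\frac1{4\sinh^2(\xi/2t)}\Big].
\end{equation}
Suppose that $\gamma_1$ is the only relevant saddle connection of direction $\theta$, and let $\mathcal A\in e^{\ii\theta}\R_+$ be its action. Taking residues in \eqref{gauss}, we obtain the predicted Stokes formula
\[
\Sum_{\theta-0}Z=\Sum_{\theta+0}Z\cdot\exp\Big(\frac1{2\ii\pi}\sum_{k\ge1}\Big(\frac1{k^2}+\frac{\mathcal A}{k\hbar}\Big)e^{-k\mathcal A/\hbar}\Big).
\]
If $\gamma_1$ is also strictly the shortest, then $F_g/F_g^\G(t_1)\to1$ exponentially fast, and the above bound on $F_g$ is attained.

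For a matrix model curve, $Y=\exp(\sum_{g\ge2}\hbar^{2g-2}P_g)$. The third theorem turns \eqref{expansion} into the identity
\begin{equation}\label{exact}
\mathcal Z_{\mathbf N}(\hbar)=\prod_{j=1}^s\mathcal Z^\G_{N_j}(\hbar)\cdot e^{\hbar^{-2}P_0+P_1}\cdot\Sum_\theta Y(\hbar),\qquad t_j=\hbar N_j .
\end{equation}

\begin{theorem}\label{T3}
$(i)$ Let $c_1,\dots,c_s$ be distinct non-degenerate critical points of $V$. Assume that $(V')^2/4$ has no saddle connection of direction $\theta$ ending at any $c_j$. Let $\Gamma_j$ be the steepest descent contour through $c_j$ on which $V-V(c_j)\in e^{\ii\theta}\R_+$. There is $t_0>0$, locally uniform in $V$, such that \eqref{exact} holds whenever $\re(e^{\ii\theta}/\hbar)>0$ and $\max_j|\hbar N_j|<t_0$. The curve is the one whose cuts open from the $c_j$.

$(ii)$ Consider a matrix model curve whose cuts are saddle connections with $t_j>0$, and which has no other relevant saddle connection of direction $\pi/2$. Prolong $\gamma_j$ at each end $a$ by the trajectory on which $\varphi-\varphi(a)\in\ii\R_+$. Bend both ends of this path into the adjacent sectors where $\re V\to+\infty$, and call the result $\Gamma_j$. Then there are constants $P_0,P_1$ such that \eqref{exact} holds, with $\theta$ slightly less than $\pi/2$, for every $\hbar>0$ for which all $t_j/\hbar$ are integers.
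\end{theorem}

If all critical points are non-degenerate, any admissible contour is a combination $\sum_jn_j\Gamma_j$ of steepest descent contours. The unconstrained partition function, divided by $N!$, is then $\sum_{N_1+\cdots+N_s=N}\prod_jn_j^{N_j}\,\mathcal Z_{\mathbf N}$. For $|\hbar N|<t_0$, part $(i)$ expresses it as a finite sum of Borel sums. Part $(ii)$ needs no small parameter. It covers the model of \cite{BIPZ} on the real line.

\begin{cor}\label{quartic}
Let $V=x^2/2+g_4x^4/4$ and $\Gamma_1=\R$. For every $g_4>0$ and every $N\ge1$, formula \eqref{exact} holds with $\hbar=1/N$ and $\theta$ slightly less than $\pi/2$.
\end{cor}

We do not continue $\wh F$ beyond its principal sheet, and we do not compute its singularities at actions that involve a zero of $M$. We also do not treat $\beta\ne2$ or the many-body interactions of \cite{BGK}.

\subsection{Method and outline}

The series $Z$ is obtained by coupling one Kontsevich--Witten tau function for each edge through a Gaussian kernel \cite{KO,Ey14,DOSS}. In Section~\ref{S2} we show that the Borel transform of this tau function at $\xi$ depends only on data along trajectories of direction $\arg\xi$ and length $|\xi|$. In Section~\ref{S3} we use Fay's identity to write $Z$ as an average of Fredholm determinants. Their Borel transforms are regular until two trajectories collide or one meets a zero of $Q$, and Hadamard's inequality controls their growth. This gives Theorem~\ref{T1}. In Section~\ref{S4} we replace two colliding edges by one Gaussian matrix model, and obtain Theorem~\ref{T2}. In Section~\ref{S5} we prove \eqref{exact} for small filling fractions by Watson's theorem, and then in general by stretching the flat metric.

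The determinantal formula has precedents. Tau functions are glued from local blocks in \cite{GL}. Hao and Neitzke \cite{HN} construct conformal blocks as Fredholm determinants on networks of trajectories. The KP integrability of the theta function series is proved in \cite{ABDKS}. Our contribution is the analysis in the Borel plane.

\subsection{Notations and basic facts}

The constants $c,C>0$ may change from line to line. The Pochhammer symbol is $(x)_k$. We write $H^\infty(\mathsf O)$ for the bounded holomorphic functions on $\mathsf O$, with the sup norm $\|h\|$.

\subsubsection*{Borel summation (see \cite{Ba})}
\begin{itemize}
\item For series without constant term, the Borel transform takes products to convolutions along $[0,\xi]$. Hence $\exp$, $\ln$ and inversion preserve holomorphy in a star-shaped domain, and preserve summability.
\item Let $D\ni0$ be open, bounded and convex. The series with $\wh f\in H^\infty(D)$ form a Banach algebra $\Ba(D)$ for the norm $|f_0|+\mathrm{diam}(D)\sup_D|\wh f|$.
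\item (Watson's theorem) A Borel sum extends to a sector of opening larger than $\pi$, where its remainder of order $m$ is at most $C^{m+1}m!\,|\hbar|^m$ for small $\hbar$. It is the only function with this property.
\end{itemize}

\subsubsection*{Flat geometry (see \cite{St,HKK})}
\begin{itemize}
\item The metric $|\dd\varphi|$ on $\C$ is complete and flat, with cone angles at least $3\pi$ at the zeros of $Q$. Two points are joined by a unique geodesic, which depends continuously on the points and on $Q$. In particular, a limit of saddle connections is a chain of parallel saddle connections, or a point.
\item A trajectory which meets no zero tends to infinity along one of finitely many asymptotic directions. This behaviour is stable under small perturbations.
\end{itemize}

\section{The Airy model}\label{S2}

\subsection{Generating series}

At $a\in\mathsf R$, choose a coordinate $z$ on $\Sigma$ such that $\eta=2z^2\dd z$. Then $\iota$ acts by $z\mapsto-z$, and $\varphi(z)=\frac43z^3$. For a collection $h$ of germs $h^a(z)=\sum_kh^a_kz^k$, put
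\[
\tau_\Sigma(h)=Z\cdot\exp\Big(\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\sum_{a_1,\dots,a_n}\Res_{a_1}\cdots\Res_{a_n}\ \omega_{g,n}\prod_ih^{a_i}(z_i)\Big).
\]
Each coefficient in $\hbar$ is a polynomial in finitely many $h_k^a$ with $k\ge1$. Let $\tau_\Ai$ be this series for $y^2=x$, where $Z=1$. Near $(a,b)\in\mathsf R^2$, write
\[
B=\delta_{ab}\frac{\dd z\,\dd w}{(z-w)^2}+\dd_z\dd_wL,\qquad L=\sum_{k,l}L^{ab}_{kl}z^kw^l,\qquad
\Delta_L=\sum_{a,b}\sum_{k,l\ge1}L^{ab}_{kl}\frac{\partial^2}{\partial h^a_k\partial h^b_l}.
\]
Adding a function of one variable to $L$ does not change $\Delta_L$. We use three known results.

\smallskip\noindent\emph{Decomposition over the edges} \cite{Ey14,DOSS}. We have
\begin{equation}\label{giv}
\tau_\Sigma(h)=e^{\Delta_L/2}\prod_{a\in\mathsf R}\tau_\Ai(h^a).
\end{equation}
These references express $\omega_{g,n}$ as a sum over stable graphs, which is the Feynman expansion of \eqref{giv}. The case $n=0$ follows from $n=1$ by the dilaton equation at each vertex.

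\smallskip\noindent\emph{The Giambelli formula} \cite{HB}. Let $\tau$ be a formal KP tau function of the times $h_k$, with $\tau(0)=1$. Define
\[
h_{z,w}(v)=\ln\frac{1-v/w}{1-v/z},\qquad K(z,w)=\frac{\tau(h_{z,w})-1}{w-z},\qquad S_h(z,w)=\frac{e^{h(z)-h(w)}-1}{z-w}.
\]
Then $K$ is a series in the monomials $z^{-m-1}w^{-n-1}$ with $m,n\ge0$, and
\begin{equation}\label{giam}
\tau(h)=\sum_{k\ge0}\frac1{k!}\Big\langle\det_{i,j\le k}S_h(z_i,w_j)\Big\rangle_k,\qquad
\langle\Xi\rangle_k=\Res\ \Xi\prod_{i=1}^kK(z_i,w_i)\,\dd z_i\,\dd w_i .
\end{equation}
Indeed, the coefficient of $z^m(-w)^n$ in $S_h$ is the hook Schur function $s_{(m|n)}$. By the Cauchy--Binet formula, \eqref{giam} is the Schur expansion of $\tau$.

\smallskip\noindent\emph{The Kontsevich--Witten theorem} \cite{Ko,BY}. The series $\tau_\Ai$ is a KP tau function, with
\begin{equation}\label{airyK}
K(z,w)=\frac{z\,\mathsf f_1(z)\mathsf f_0(-w)+w\,\mathsf f_0(z)\mathsf f_1(-w)-z-w}{w^2-z^2},
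\end{equation}
where
\[
\mathsf f_0(z)=\sum_{k\ge0}\frac{(\frac16)_k(\frac56)_k}{k!}\Big(\frac{-\hbar}{\varphi(z)}\Big)^k,\qquad
\mathsf f_1(z)=\sum_{k\ge0}\frac{(-\frac16)_k(\frac76)_k}{k!}\Big(\frac{-\hbar}{\varphi(z)}\Big)^k .
\]
This kernel has no term of order $\hbar^0$. Until Section~\ref{S4}, $K$ and $\langle\cdot\rangle_k$ refer to \eqref{airyK}.

\subsection{The Borel transform of the kernel}

Let $\mathsf X_\xi=\{z:\varphi(z)\in[-\xi,\xi]\}$. This is a star made of six segments of length $(3|\xi|/4)^{1/3}$.

\begin{lemma}\label{Lkernel}
The function $\wh K(z,w;\xi)$ is holomorphic on the set where $z,w\notin\mathsf X_\xi$, and vanishes at $z=\infty$ and at $w=\infty$. If $z$ and $w$ are at distance at least $\varepsilon\in(0,1]$ from $\mathsf X_\xi$, then $|\wh K|\le C\big((1+|\xi|)/\varepsilon\big)^C$.
\end{lemma}

\begin{pf}
We have $\wh{\mathsf f}_0=\partial_\xi\,{}_2F_1(\frac16,\frac56;1;-\xi/\varphi(z))$, and similarly for $\mathsf f_1$. Both functions are holomorphic for $z\notin\mathsf X_\xi$. The Borel transform of the numerator of \eqref{airyK} is built from them by convolution along $[0,\xi]$, so it is holomorphic for $z,w\notin\mathsf X_\xi$. It vanishes on $w=\pm z$ for large $z$, hence for all $z$. This gives the holomorphy of $\wh K$, and \eqref{airyK} gives its decay.

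The hypergeometric equation has regular singularities. At distance $\varepsilon$ from $\mathsf X_\xi$ we have $|\varphi(z)-\xi'|\ge\varepsilon^3$ for all $\xi'\in[-\xi,\xi]$. The numerator therefore satisfies the stated bound when $z$ and $w$ are at distances exactly $\varepsilon$ and $\varepsilon/2$. There $|z\pm w|\ge\varepsilon/2$, because $\mathsf X_\xi=-\mathsf X_\xi$. The maximum principle in each variable completes the proof.
\end{pf}

Let $\Xi$ be holomorphic near $0\in\C^{2k}$. For small $\xi$, the convolution formula gives
\begin{equation}\label{conv}
\wh{\langle\Xi\rangle_k}(\xi)=\xi^{k-1}\int\dd\boldsymbol\ell\oint\Xi\ \prod_{i=1}^k\wh K(z_i,w_i;\ell_i\xi)\,\frac{\dd z_i\,\dd w_i}{(2\ii\pi)^2}.
\end{equation}
Here $\boldsymbol\ell$ runs over the simplex $\{\ell_i\ge0,\ \sum_i\ell_i=1\}$, of volume $1/(k-1)!$, and $z_i,w_i$ run over contours around $\mathsf X_{\ell_i\xi}$. By Lemma~\ref{Lkernel}, the contours can be taken arbitrarily close to these stars. Formula \eqref{conv} thus continues the Borel transform to every $\xi$ such that $\Xi$ is holomorphic near the star-shaped compact set $\bigcup_{\boldsymbol\ell}\prod_i\mathsf X_{\ell_i\xi}^2$.

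\subsection{Growth in the times}

The next two lemmas are needed only in Section~\ref{S4}.

\begin{lemma}\label{Lairy}
Let $D\ni0$ be open, bounded and convex, and let $\mathsf O$ be an open set containing the closure of $\bigcup_{\xi\in D}\mathsf X_\xi$. Then $\tau_\Ai:H^\infty(\mathsf O)\to\Ba(D)$ is entire, and $\|\tau_\Ai(h)\|\le C_\varepsilon e^{\varepsilon\|h\|^2}$ for every $\varepsilon>0$.
\end{lemma}

\begin{pf}
Apply \eqref{conv} to the $k$-th term of \eqref{giam}, with contours at distance $ck^{-1/3}$ from the stars. They lie in a fixed compact subset of $\mathsf O$, on which $|S_h|\le Ce^{2\|h\|}$.

At least $k'=\lceil k/2\rceil$ of the $\ell_i$ are at most $2/k$, and the corresponding variables satisfy $|z_i|\le Ck^{-1/3}$. The determinant is antisymmetric in these variables, so it vanishes to order $k'(k'-1)/2$ when they tend to $0$. By the Schwarz lemma on a fixed polydisc, Hadamard's inequality and Lemma~\ref{Lkernel}, the $k$-th term has norm at most
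\[
\exp\big(2k\|h\|+Ck^2-ck^2\ln k\big).
\]
We conclude by using $2k\|h\|\le\varepsilon\|h\|^2+k^2/\varepsilon$ and summing over $k$.
\end{pf}

\begin{lemma}\label{Lheat}
Let $\mathsf O\Subset\mathsf O'$ be finite disjoint unions of planar domains containing $\mathsf R$, and let $L\in H^\infty(\mathsf O'\times\mathsf O')$ be symmetric. Let $\Psi:H^\infty(\mathsf O)\to\Ba(D)$ be entire, with coefficients polynomial in finitely many $h^a_k$, $k\ge1$. If $\|\Psi(h)\|\le C_0e^{\varepsilon\|h\|^2}$, then
\[
\Big\|\frac{\Delta_L^n\Psi(0)}{2^nn!}\Big\|\le C_0\,(C\varepsilon\|L\|)^n ,
\]
where $C$ depends only on $\mathsf O$ and $\mathsf O'$.
\end{lemma}

\begin{pf}
Cauchy's formula writes $L$ on $\mathsf O\times\mathsf O$ as an integral of products $f_1(z)f_2(w)$ with $\|f_i\|\le1$, against a measure of mass at most $C\|L\|$. So $\|\Delta_L^n\Psi(0)\|$ is at most $(C\|L\|)^n$ times the norm of the $2n$-th differential of $\Psi$ at $0$. By Cauchy's inequalities, this norm is at most $(2n/r)^{2n}C_0e^{\varepsilon r^2}$ for every $r>0$. Take $r^2=n/\varepsilon$.
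\end{pf}

\section{Borel summability}\label{S3}

\subsection{A determinantal formula}

Let $\mathsf g$ be the genus of $\Sigma$, $\Omega$ its period matrix and $\mathbf v$ its Abel map. Let $E(p,q)$ be the prime form, normalised by $E\sim z-w$ in local coordinates. Put
\[
\Theta(\rho)=\sum_{m\in\mathbb Z^{\mathsf g}}e^{\ii\pi m\cdot\Omega m+2\ii\pi m\cdot\rho},\qquad
\mathcal S_\rho(p,q)=\frac{\Theta(\rho+\mathbf v(p)-\mathbf v(q))}{\Theta(\rho)\,E(p,q)},
\]
with $\Theta=1$ if $\mathsf g=0$. Let $p_a$ be the inverse of the coordinate $z$ at $a$. We trivialise half-differentials in these coordinates and define
\[
R_{ab}(z,w)=\mathcal S_\rho(p_a(z),p_b(w))-\frac{\delta_{ab}}{z-w},\qquad
\mathcal D_\rho=\sum_{k\ge0}\frac1{k!}\sum_{a_1,\dots,a_k\in\mathsf R}\Big\langle\det_{i,j\le k}R_{a_ia_j}(z_i,w_j)\Big\rangle_k .
\]
The functions $R_{ab}$ are holomorphic near $0$, and the $k$-th term is $O(\hbar^k)$.

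\begin{prop}\label{Pdet}
There is a probability measure $\mathsf m$, with compact support in $\{\Theta\ne0\}$, such that $Z=\int\Theta(\rho)\,\mathcal D_\rho\,\dd\mathsf m(\rho)$.
\end{prop}

\begin{pf}
For a polynomial $f$ in the $h_k^a$, put
\[
\E_\rho f=\frac1{\Theta(\rho)}\sum_{m\in\mathbb Z^{\mathsf g}}e^{\ii\pi m\cdot\Omega m+2\ii\pi m\cdot\rho}\,\big(e^{\Delta_L/2}f\big)(2\ii\pi\,m\cdot\mathbf v).
\]
We apply $\E_\rho$ to power series in $z_i,w_i$ coefficient by coefficient. Since $B=\dd\dd\ln E$, we may take $L=\ln(E/(z-w))$ for $a=b$, and $L=\ln E$ for $a\neq b$.

Let $J_{ij}=\delta_{a_ia_j}/(z_i-w_j)$ and $J^h_{ij}=e^{h^{a_i}(z_i)-h^{a_j}(w_j)}J_{ij}$. Evaluate $\det J$ by Cauchy's determinant formula in each block. The Gaussian average replaces the resulting differences by prime forms, and the sum over $m$ produces a theta function:
\[
\E_\rho\det J^h=\frac{\Theta\big(\rho+\sum_i\mathbf v(z_i)-\sum_i\mathbf v(w_i)\big)}{\Theta(\rho)}\ \frac{\prod_{i<j}E(z_i,z_j)E(w_j,w_i)}{\prod_{i,j}E(z_i,w_j)}=\det\mathcal S_\rho(z_i,w_j).
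\]
Here $z_i,w_i$ stand for their images under $p_{a_i}$. The last equality is Fay's identity \cite[Corollary 2.19]{Fay}.

The same identity holds for each minor having as many rows as columns at every point of $\mathsf R$. Only these minors of $J^h$ occur in the expansion of $\det(J^h-J)$, since $J$ is block diagonal. Hence $\E_\rho\det(J^h-J)=\det R_{a_ia_j}(z_i,w_j)$. By \eqref{giam} and \eqref{giv},
\begin{equation}\label{theta}
\Theta(\rho)\,\mathcal D_\rho=\Theta(\rho)\,\E_\rho\prod_a\tau_\Ai(h^a)=\sum_{m\in\mathbb Z^{\mathsf g}}e^{\ii\pi m\cdot\Omega m+2\ii\pi m\cdot\rho}\,\tau_\Sigma(2\ii\pi\,m\cdot\mathbf v).
\end{equation}
Each coefficient of the right-hand side is entire in $\rho$, and its integral over $[0,1]^{\mathsf g}$ is the corresponding coefficient of $\tau_\Sigma(0)=Z$.

Near any $\rho_0$, we can choose a vector $\rho'$ such that $\Theta(\rho+\zeta\rho')\ne0$ for $|\zeta|=1$. Replace the value at $\rho$ by the mean over this circle. A finite partition of unity on the cube then gives $\mathsf m$.
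\end{pf}

\subsection{Continuation along trajectories}

Put $\mathsf U=\{z:\varphi(z)\in\mathsf D\}$. Given $\theta$, put $\mathsf U_\varepsilon=\{z:|\im(e^{-\ii\theta}\varphi(z))|<\varepsilon\}$. These sets are star-shaped.

\begin{lemma}\label{Lgeo}
Each $p_a$ extends to an injective holomorphic map $\mathsf U\to\Sigma$, whose image contains no zero of $Q$ other than $a$. Moreover:
\begin{itemize}
\item[$(i)$] If $a\ne b$, $\xi\in\mathsf D$, $\ell,\ell'\geq0$ and $\ell+\ell'\le1$, then $p_a(\mathsf X_{\ell\xi})$ and $p_b(\mathsf X_{\ell'\xi})$ are disjoint.
\item[$(ii)$] If $\delta=\delta(\theta)>0$, every $R_{ab}$ is holomorphic on $\mathsf U_{\delta/4}^2$. Uniformly for $\rho$ in the support of $\mathsf m$, it satisfies there
\[
|R_{ab}(z,w)|\le\Lambda^C,\qquad\Lambda=2(1+|z|)(1+|w|)/\delta .
\]
\end{itemize}
\end{lemma}

\begin{pf}
The map $p_a$ sends rays from $0$ to lifts of trajectories from $a$. It continues along such a ray until the trajectory meets a zero of $Q$, and by the definition of $\mathsf D$ this does not happen in $\mathsf U$. By uniqueness of geodesics, the projection of $p_a(z)$ to the $x$-plane determines $\pm z$. Since $p_a(-z)=\iota p_a(z)\ne p_a(z)$ for $z\neq0$, the map is injective.

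$(i)$ Two trajectories of the same direction which meet at a regular point continue each other. An intersection would therefore give a saddle connection from $a$ to $b$ with action in $[-\xi,\xi]$. This contradicts $\xi\in\mathsf D$.

$(ii)$ We have $\mathsf U_\delta\subset\mathsf U$. We claim that the sets $p_a(\mathsf U_{\delta/2})$ are pairwise disjoint. From a point common to those of $a$ and $b$, move perpendicularly to the direction $\theta$ until reaching a trajectory from $b$. This takes a distance less than $\delta/2$. Then follow that trajectory to $b$. The whole path stays in $p_a(\mathsf U_\delta)$, which forces $b=a$.

Fix a smooth conformal metric on $\Sigma$. We have $p_a^*\eta=2z^2\dd z$, and $\eta$ has a double zero at $a$. Its other zeros are at flat distance at least $\delta/2$ from $p_a(\mathsf U_{\delta/2})$. Near its poles, $|\eta|\le C(1+|\varphi|)^2$. It follows that on $\mathsf U_{\delta/2}$ both $|p_a'(z)|$ and its inverse are at most $(2(1+|z|)/\delta)^C$.

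For $z\in\mathsf U_{\delta/4}$, the closed disc with centre $z$ and radius $r=c\delta(1+|z|)^{-2}$ lies in $\mathsf U_{\delta/2}$. Its image contains a ball of radius $\Lambda^{-C}$ around $p_a(z)$. For $w\in\mathsf U_{\delta/2}$, the point $p_b(w)$ is outside this ball, unless $a=b$ and $|z-w|<r$.

The trajectories from $\mathsf R$ have bounded length in the smooth metric, so their lifts stay in a compact part of the universal cover. There $|\mathcal S_\rho(p,q)|\le C/\mathrm{dist}(p,q)$, the distance being measured on $\Sigma$. This proves the bound outside the excluded case. In that case, apply the maximum principle to $R_{aa}(z,\cdot)$ on the disc.
\end{pf}

\subsection{Proof of Theorem~\ref{T1}}

Apply \eqref{conv} to the $k$-th term of $\mathcal D_\rho$. The function $R_{aa}$ is holomorphic on $\mathsf U^2$, because $p_a$ is injective. An entry with $a_i\ne a_j$ has $i\ne j$, hence $\ell_i+\ell_j\le1$, and Lemma~\ref{Lgeo}$(i)$ shows that it has no pole. So the $k$-th term has a Borel transform holomorphic in $\mathsf D$.

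For $\xi$ in a compact subset of $\mathsf D$, the contours can be taken at a fixed distance from the stars, and the entries are bounded on them. Hadamard's inequality bounds the $k$-th term by $C^kk^{k/2}/(k!\,(k-1)!)$. Thus $\wh{\mathcal D}_\rho$ is holomorphic in $\mathsf D$, and by Proposition~\ref{Pdet} so is $\wh Z$.

Now let $\xi=re^{\ii\theta}$ with $\delta=\delta(\theta)>0$. Take the contours of $z_i,w_i$ at distance $c\delta/(1+\ell_ir)$ from $\mathsf X_{\ell_i\xi}$, so that they lie in $\mathsf U_{\delta/4}$. The bound of Lemma~\ref{Lgeo}$(ii)$ factorises over rows and columns. With Lemma~\ref{Lkernel} and Hadamard's inequality, it bounds the contour integral in \eqref{conv} by
\[
k^{k/2}\prod_{i=1}^k\Big(\frac{C(1+\ell_ir)}\delta\Big)^q\le k^{k/2}\Big(\frac{C(1+r/k)}\delta\Big)^{qk}
\]
for some fixed $q$. The $k$-th term is therefore at most
\[
\big(C\delta^{-q}(1+r)(1+r/k)^qk^{-3/2}\big)^k\le\Big(\frac{r'}k\Big)^{3k/2}+\Big(\frac{r'}k\Big)^{(q+3/2)k},
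\]
where $r'=C\delta^{-q}(1+r)^\kappa$ and $\kappa=(q+1)/(q+3/2)\in[2/3,1)$. The sum over $k$ is at most $e^{Cr'}$, which proves \eqref{growth}. The statements on $F=\ln Z$ follow.\hfill$\Box$

\medskip
All constants in this proof are locally uniform in $(M,\sigma)$ at fixed degrees.

The proof also shows that the series \eqref{theta} is Borel summable, and it is unchanged if $\Theta$ carries a characteristic. The residues of $2\ii\pi\,\mathbf v\,\omega_{g,n}$ are $B$-periods, that is, derivatives in the filling fractions \cite{EO}. So \eqref{theta} is the multi-cut expansion of \cite{Ey09,BG2,BGK} at $\beta=2$, with the arguments of the theta function treated as parameters.

\section{The singularities attached to a cut}\label{S4}

\subsection{The Gaussian model}

Parametrise the Gaussian curve by $x=\sqrt t\,u$ and $u=\zeta+1/\zeta$, and put $N=t/\hbar$. For $|\zeta|>1$ we have $\varphi=t\varphi^\G$, where
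\[
\varphi^\G=\tfrac12(\zeta^2-\zeta^{-2})-2\ln\zeta .
\]
Let $\mathsf H$ be the set $\{\re\varphi^\G=0\}$ in the $u$-plane. For $\zeta=e^{r+\ii\vartheta}$, its equation is $\sinh(2r)\cos(2\vartheta)=2r$. So $\mathsf H$ is a tree made of $[-2,2]$ and four infinite legs. These are the trajectories of direction $\arg(\ii t)$ from the edges.

Let $\tau^\G$ be the generating series of this curve, and $\Psi^\G(h)=\tau^\G(h)/\tau^\G(0)$. The next lemma shows that the collision of the two edges produces no singularity in $\Psi^\G$, provided $h$ is single-valued around the cut.

\begin{lemma}\label{Lgue}
For each $T>0$, there is a compact connected set $\mathsf H_T$ with $[-2,2]\subset\mathsf H_T\subset\mathsf H$ and the following property. If $\mathsf O$ is a neighbourhood of its preimage in the $\zeta$-plane, there is a convex neighbourhood $D$ of $[-\ii Tt,\ii Tt]$ such that $\Psi^\G:H^\infty(\mathsf O)\to\Ba(D)$ is entire and $\|\Psi^\G(h)\|\le Ce^{C\|h\|^2}$.
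\end{lemma}

\begin{pf}
By scaling we may take $t=1$. The sign of $\eta$ is irrelevant, since changing it replaces $\hbar$ by $-\hbar$.

\smallskip\noindent\emph{Reduction to linear statistics.} Write $h(\zeta)-h(1/\zeta)=f(\zeta)-f(1/\zeta)$, with $f$ holomorphic near the closed unit disc and $f(0)=0$. This identity continues $f$ along the legs outside the disc. Hence $H(u)=f(\zeta)+f(1/\zeta)$ is holomorphic, and bounded by $C\|h\|$, on a fixed neighbourhood of $\mathsf H_T$.

For $2g-2+n>0$, the forms $\omega_{g,n}$ are odd under $\zeta\mapsto1/\zeta$ and have poles only at $\pm1$. In each variable,
\[
\sum_{a=\pm1}\Res_a\,h\,\omega_{g,n}=\frac1{2\ii\pi}\oint_{|\zeta|=1+\varepsilon}\big(h(\zeta)-h(1/\zeta)\big)\,\omega_{g,n}=\frac1{2\ii\pi}\oint_{|\zeta|=1+\varepsilon}H\,\omega_{g,n}.
\]
The last integrals are the coefficients of the cumulants of linear statistics of the GUE \cite{Ey04}. Therefore, as formal series,
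\[
\Psi^\G(h)=e^{-\mathrm{Var}(H)/2}\,\mathcal T(H),\qquad\mathcal T(H)=\E_{\rm GUE}\exp\Big(\sum_iH(x_i)-N\int H\,\dd\mu_{\rm sc}\Big).
\]
Here $\mu_{\rm sc}$ is the semicircle law, and the limiting variance satisfies $|\mathrm{Var}(H)|\le C\|h\|^2$.

\smallskip\noindent\emph{The kernel.} The series $\mathcal T$ is a KP tau function \cite{HB}, so it satisfies \eqref{giam}. To find its kernel, let $\mathcal N$ be a real Gaussian variable with mean $0$ and variance $1/N$. The monic Hermite polynomials are $\E(u+\ii\mathcal N)^n$, and their normalised Cauchy transforms are $\E(u-\mathcal N)^{-n-1}$. The formula for a ratio of characteristic polynomials \cite{BDS} reads
\[
\E_{\rm GUE}\prod_i\frac{w-x_i}{z-x_i}=\E(w+\ii\mathcal N)^N\,\E(z-\mathcal N)^{-N}-\E(w+\ii\mathcal N)^{N-1}\,\E(z-\mathcal N)^{-N-1}.
\]
We use $\int\ln(u-x)\,\dd\mu_{\rm sc}(x)=\ln\zeta+1/(2\zeta^2)$ and shift the Gaussian variable. This gives
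\begin{equation}\label{gueK}
\mathcal T(h_{z,w})=\alpha_0(w;N)\,\alpha_0(z;-N)-\alpha_{-1}(w;N)\,\alpha_{-1}(z;-N),
\end{equation}
where $\alpha_m(u;N)$ is the formal saddle point expansion at $\nu=0$ of
\[
\sqrt{\frac N{2\pi}}\int(\zeta+\nu)^me^{N\Phi(\nu)}\,\frac{\dd\nu}\ii,\qquad\Phi(\nu)=\frac{\nu^2}2-\frac\nu\zeta+\ln\Big(1+\frac\nu\zeta\Big).
\]

Define $\nu(\chi)$ near $0$ by $\Phi(\nu)=-\chi^2$, and put $\psi(\chi)=(\zeta+\nu)^m\nu'(\chi)/(\ii\sqrt2)=\sum_k\psi_k\chi^k$. Then
\[
\alpha_m=\sum_k\psi_{2k}\,(\tfrac12)_k\,N^{-k},\qquad\wh\alpha_m(\xi)=\partial_\xi\,\frac1\pi\int_0^\pi\psi(\sqrt\xi\cos\vartheta)\,\dd\vartheta .
\]
Since $\dd\nu/\dd\Phi$ is bounded near $\infty$ and is $O(\nu+\zeta)$ near $-\zeta$, the function $\nu$ cannot reach either point along a bounded segment. It therefore continues along $\chi^2\in[0,\xi]$ unless it reaches the other critical point $1/\zeta-\zeta$. At that point $\re\Phi=\re\varphi^\G$. For imaginary $\xi$, this obstruction requires $u\in\mathsf H$.

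If $|\xi|\le T$ and $u$ is large, there is no obstruction, because on bounded sets $\Phi$ is a small perturbation of $\nu^2/2$, holomorphic in $1/\zeta$. So $\wh\alpha_m$ is holomorphic near $(\mathbb P^1\setminus\mathsf H_T)\times[-\ii T,\ii T]$ for a suitable $\mathsf H_T$.

\smallskip\noindent\emph{Summation.} Take two disjoint contours around $\mathsf H_T$, inside a simply connected domain on which $|S_H|\le Ce^{C\|h\|}$. For $D$ thin enough, \eqref{gueK} shows that the kernel of $\mathcal T$ is bounded in $\Ba(D)$ on their product. We replace the residues in \eqref{giam} by integrals over these contours. In each degree in $H$ and each order in $\hbar$, the resulting identity holds for polynomials $H$, hence for all $H$ by Runge's theorem.

Map the domain conformally to a disc. Antisymmetry and the Schwarz lemma give, on the contours,
\[
|\det S_H(z_i,w_j)|\le k^{k/2}\big(Ce^{C\|h\|}\big)^ke^{-ck(k-1)} .
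\]
Thus \eqref{giam} converges in $\Ba(D)$, uniformly for bounded $h$, and its sum has norm at most $Ce^{C\|h\|^2}$.
\end{pf}

\subsection{Proof of Theorem~\ref{T2}}

\noindent\emph{Holomorphy along the ray.} For this step we may discard the $\gamma_j$ whose direction is not $\theta$, since by \eqref{gauss} their Gaussian factors are regular on the ray.

Consider the union of the trajectories of direction $\theta$ from $\mathsf R$. Each component consists either of three infinite legs, or of one $\gamma_j$ and four infinite legs. In the second case, a neighbourhood of its preimage in $\Sigma$ is isomorphic to a neighbourhood of the preimage of $\mathsf H$ in the Gaussian curve with parameter $t_j$, by a map preserving $\eta$. Indeed, both are glued from two charts $z$ along a saddle connection of the same action.

Define $B^0$ on these neighbourhoods as $\dd\zeta\,\dd\zeta'/(\zeta-\zeta')^2$ on a Gaussian component, as $\dd z\,\dd w/(z-w)^2$ on any other component, and as $0$ between different components. Then $B-B^0$ is holomorphic. Its periods vanish, because the lifts of the $\gamma_j$ generate the homology of the neighbourhoods. Hence $B-B^0=\dd\dd L^1$, with $L^1$ symmetric, single-valued and holomorphic. Near $\mathsf R^2$ we write $L=L^0+L^1$, and we put
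\[
Z_\lambda=\Big(e^{\Delta_{L^0+\lambda L^1}/2}\prod_a\tau_\Ai\Big)(0).
\]
By \eqref{giv}, $Z_1=Z$ and $Z_0=\prod_jZ^\G(t_j)$. Moreover,
\[
\frac{Z_\lambda}{Z_0}=\sum_{n\ge0}\lambda^nY_n,\qquad Y_n=\frac{\Delta_{L^1}^n\Psi(0)}{2^nn!},
\]
where $\Psi$ is the product of one $\Psi^\G$ for each $\gamma_j$ and one $\tau_\Ai$ for each remaining edge. We estimate $Y_n$ on two domains.

Fix a segment $[0,Te^{\ii\theta}]$. By Lemmas~\ref{Lairy} and~\ref{Lgue}, it has a convex neighbourhood $D$ such that $\|\Psi(h)\|\le Ce^{C\|h\|^2}$ in $\Ba(D)$. Lemma~\ref{Lheat} gives $|\wh Y_n|\le C^{n+1}$ on $D$.

Next, take small discs around the points of $\mathsf R$, on which both $L^0$ and $L^1$ are bounded. Lemma~\ref{Lairy} applies to every edge, on a small disc $D_0\subset D$ around $0$. Since $\varepsilon$ is arbitrary there, Lemma~\ref{Lheat} shows that $\lambda\mapsto Z_\lambda$ is entire with values in $\Ba(D_0)$. Hence $|\wh Y_n|\le C_\varepsilon\varepsilon^n$ on $D_0$, for every $\varepsilon>0$.

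By the two-constants theorem, on each compact subset of $D$ there is $\vartheta>0$ such that
\[
|\wh Y_n|\le(C_\varepsilon\varepsilon^n)^\vartheta\,C^{(n+1)(1-\vartheta)} .
\]
Taking $\varepsilon$ small, we see that $\sum_n\wh Y_n$ converges in $D$. It continues $\wh Y$, and $T$ is arbitrary. With Theorem~\ref{T1}, this shows that $\wh Y$ is holomorphic in a full sector around $\theta$.

\smallskip\noindent\emph{Growth.} By \eqref{gauss}, the Borel transform of $F^\G(t_j)$ is at most $C\delta(\theta')^{-2}$ on the ray of direction $\theta'$. So $\wh Y$ satisfies a bound of the form \eqref{growth}. For $\theta'$ near $\theta$ we have $\delta(\theta')\ge c\min_j|\sin(\theta'-\arg(\ii t_j))|$.

On a fixed small disc around $e^{\ii\theta}$, the functions
\[
U_r(\xi)=(1+r)^{-\kappa}\ln^+|\wh Y(r\xi)|
\]
are subharmonic and bounded by $C\delta(\arg\xi)^{-C}$. For $q>0$ small, $U_r^q$ therefore has bounded integral over the disc. The Hardy--Littlewood inequality states that a non-negative subharmonic function satisfies $U(\text{centre})^q\le C_q\,\mathrm{mean}(U^q)$ for every $q>0$; see the proof of \cite[\S9, Lemma 2]{FS}. Hence $U_r(e^{\ii\theta})\le C$, and likewise in nearby directions.\hfill$\Box$

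\medskip
The final bound is locally uniform in $(M,\sigma)$, because it uses only the constants of Theorem~\ref{T1}. The Taylor coefficients of $\wh Y$ are holomorphic in $(M,\sigma)$. By Montel's theorem, so are $\wh Y$ and $\Sum_\theta Y$.

\section{The partition function at finite $N$}\label{S5}

\subsection{Small filling fractions}

We recall the solution of formal matrix integrals \cite{Ey04,CE,EO}. For small $\mathbf t=(t_1,\dots,t_s)$, there is a unique matrix model curve with potential $V$, filling fractions $\mathbf t$, and $\sigma$ close to $\prod_j(x-c_j)^2$. It depends holomorphically on $(V,\mathbf t)$, and it satisfies Hypothesis~\ref{hyp} when no $t_j$ vanishes. There are functions $P_g(\mathbf t)$, holomorphic at $0$, such that for each fixed $\mathbf N$ the Laplace expansion of \eqref{ZN} is
\begin{equation}\label{formal}
\mathcal Z_{\mathbf N}\sim\prod_j\mathcal Z^\G_{N_j}\cdot\exp\Big(\sum_{g\ge0}\hbar^{2g-2}P_g(\hbar\mathbf N)\Big),\qquad\hbar\to0 .
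\end{equation}
For $g\ge2$ we have $P_g=F_g-\sum_jF_g^\G(t_j)$. For all $g$, the derivatives of $P_g$ with respect to $V$ are residues at infinity of polynomials times $\omega_{g,1}$, with $\omega_{0,1}=\eta$.

The loop equations identify $P_g$ up to a term independent of $V$. For $g\geq2$ this term is fixed by moving the wells apart, that is, by replacing $V(x)$ with $\lambda^2V(x/\lambda)$ and letting $\lambda\to\infty$. The perturbative coefficient then tends to $0$. The kernel $B$ degenerates to the Gaussian kernels, so $F_g\to\sum_jF_g^\G(t_j)$ by \eqref{giv}.

The $F_g$ are holomorphic and single-valued on a punctured polydisc $\{0<|t_j|<2t_*\}$ independent of $g$. Their Laurent expansions show that all $P_g$ with $g\ge2$ are holomorphic on the full polydisc.

\medskip
\begin{pf}[Proof of Theorem~\ref{T3}$(i)$]
For small $\mathbf t$, the two edges near $c_j$ are joined by a short saddle connection, which we take as the cut $\gamma_j$. As $\mathbf t\to0$, any other relevant saddle connection accumulates on a chain of parallel saddle connections of $(V')^2/4$ starting from some $c_j$. Its direction therefore stays away from $\theta$.

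For $t_*$ small, Theorem~\ref{T2} thus applies uniformly on the torus $|t_1|=\cdots=|t_s|=t_*$. There $\wh Y(\mathbf t;\xi)$ is holomorphic in $\xi$ on the union of a fixed disc and a fixed sector around $\theta$, and bounded by $\exp(C(1+|\xi|)^\kappa)$.

Take its Cauchy integral in $\mathbf t$ over the torus. Since the coefficients of $Y$ are holomorphic in the polydisc, the result has Taylor series $\wh Y(\mathbf t;\cdot)$ at $\xi=0$. So the same holomorphy and the same type of bound hold for all $|t_j|\le t_0=t_*/2$, including $\mathbf t=0$.

It follows that $\Sum_\theta Y(\mathbf t;\hbar)$ satisfies Watson's remainder estimates, uniformly in $\mathbf t$, in a sector of opening larger than $\pi$. Fix $\mathbf N$ and substitute $\mathbf t=\hbar\mathbf N$. The coefficient of $\hbar^m$ is holomorphic in $\mathbf t$ and bounded by $C^{m+1}m!$, so Taylor's formula shows that the estimates persist. Thus $\Sum_\theta Y(\hbar\mathbf N;\hbar)$ is the Borel sum of the series obtained by the same substitution.

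On the other side, expand the Vandermonde determinant in \eqref{ZN}. Up to a power of $\hbar$ and the factor $e^{-\sum_jN_jV(c_j)/\hbar}$, the integral is a polynomial in the quantities
\[
\hbar^{-1/2}\int_{\Gamma_j}x^k\,e^{-(V(x)-V(c_j))/\hbar}\,\dd x .
\]
Taking $V-V(c_j)$ as integration variable shows that these are Borel sums in the directions near $\theta$, because $\Gamma_j$ meets no other critical point.

Finally, $\hbar^{-2}P_0(\hbar\mathbf N)+P_1(\hbar\mathbf N)+\sum_jN_jV(c_j)/\hbar$ is holomorphic at $\hbar=0$. By \eqref{formal} and Watson's theorem, \eqref{exact} holds for small $\hbar$. Both sides are holomorphic in the half-disc of the statement, so it holds there.
\end{pf}

\subsection{Arbitrary filling fractions}

\begin{pf}[Proof of Theorem~\ref{T3}$(ii)$]
Fix $\hbar$ and $\mathbf N$. We call the direction $\pi/2$ vertical.

\smallskip\noindent\emph{The deformation.} For $\lambda\ge1$, replace the flat coordinate $\varphi$ by $\lambda\re\varphi+\ii\im\varphi$. The new flat surface is glued from half-planes and strips in the same pattern. It is therefore defined by a polynomial $Q_\lambda$ with zeros of the same orders, which depends continuously on $\lambda$ once its two leading coefficients are fixed \cite{HKK}.

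Vertical trajectories and their lengths are unchanged. So $Q_\lambda$ satisfies the hypothesis of $(ii)$, with the same $t_j$ and some potential $V_\lambda$. The contours $\Gamma_j$ keep their asymptotic directions.

\smallskip\noindent\emph{Analyticity.} Near each $Q_\lambda$, the pair $(V',\mathbf t)$ is a system of holomorphic coordinates on the space of $(M,\sigma)$. The dimensions agree, so it suffices to check that the differential is injective. A variation which fixes $(V',\mathbf t)$ changes $\eta$ by a holomorphic differential with zero $A$-periods, hence by $0$. This gives $2\sigma\dot M+M\dot\sigma=0$, and then $\dot\sigma=\dot M=0$ by Hypothesis~\ref{hyp}.

Keep $\mathbf t$ fixed and let $V$ vary near $V_\lambda$. The cuts remain vertical saddle connections. No other relevant saddle connection is nearly vertical, since a limit of such connections would be a vertical chain other than a cut. By Theorem~\ref{T2}, $\Sum_\theta Y(\hbar)$ is holomorphic in $V$, and it does not depend on $\theta$ for $\theta$ slightly less than $\pi/2$.

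The integral $\mathcal Z_{\mathbf N}$ is holomorphic in $V$ too. The functions $P_0$ and $P_1$ continue along the path, because their differentials are holomorphic. By the identity theorem, it suffices to prove \eqref{exact} for all $V$ near $V_\lambda$, for one large value of $\lambda$.

\smallskip\noindent\emph{The limit $\lambda\to\infty$.} Divide $V_\lambda$, $\mathbf t$ and $\hbar$ by $\lambda$. Then translate $x$ and rescale it by a positive factor, so that the polynomial regains its two leading coefficients. These operations preserve the form of \eqref{exact}, the explicit factors being absorbed in $P_0$. In the new normalisation, $\re\varphi$ is as it was for $\lambda=1$, while $\im\varphi$ has been divided by $\lambda$.

For polynomials $Q$ of given degree and leading coefficient, a path of Euclidean diameter $r$ has flat length at least $cr^{1+\deg Q/2}$. To see this, remove discs of radius $r/(4\deg Q)$ around the zeros. Hence the zeros stay bounded, and a subsequence of the polynomials converges to some $Q_\infty$.

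The two ends of $\gamma_j$ merge at a point $c_j$, since their flat distance tends to $0$. No other zero joins them, since the action of every other relevant saddle connection keeps a fixed non-zero real part. Thus $Q_\infty=(V_\infty')^2/4$, and the $c_j$ are distinct non-degenerate critical points of $V_\infty$. The integral of $|\im\dd\varphi|$ along any geodesic between zeros is $O(1/\lambda)$, so all saddle connections of $Q_\infty$ have direction $0$.

For large $\lambda$ in the subsequence, we are therefore in the situation of part $(i)$, with a potential close to $V_\infty$ and filling fractions $t_j/\lambda$. The two legs prolonging $\gamma_j$ converge to the two halves of the contour through $c_j$ on which $V_\infty-V_\infty(c_j)\in\ii\R_+$. After bending, $\Gamma_j$ joins the same sectors at infinity as the contour of part $(i)$, which then gives \eqref{exact}.
\end{pf}

\begin{pf}[Proof of Corollary~\ref{quartic}]
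The equilibrium measure has one cut $[-b,b]$, and
\[
y=\tfrac12\big(1+\tfrac12g_4b^2+g_4x^2\big)\sqrt{x^2-b^2}.
\]
The polynomial $M$ has two zeros $\pm\ii x_0$. All periods of $\eta$ are imaginary, so $|\re\varphi|$ is single-valued when $\varphi$ is based at $b$, and it vanishes on the cut. On the segment from $0$ to $\ii x_0$, the form $y\,\dd x$ is real and of constant sign. Hence $\re\varphi(\pm\ii x_0)\ne0$, and the cut is the only relevant vertical saddle connection, for every $g_4>0$.

It remains to identify $\Gamma_1$. The asymptotic directions of its legs do not depend on $g_4$, by continuity. Letting $g_4\to0$ amounts to letting $t\to0$ at fixed $V$. In that limit, the legs converge to the contour through $0$ on which $V\in\ii\R_+$. This contour goes to $\pm e^{\ii\pi/8}\infty$, and the adjacent sectors where $\re V\to+\infty$ contain the two real half-axes. So $\Gamma_1$ can be deformed to $\R$, and Theorem~\ref{T3}$(ii)$ applies.
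\end{pf}

\end{document}
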